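\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ord}{\mathrm{ord}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{K-stable Fano complete intersections of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{We work over the field of complex numbers, and $\log$ is the natural logarithm.}

\begin{document}

\begin{abstract}
We show that a smooth Fano complete intersection of dimension $n$, degree $d$ and index $r$ is K-stable whenever $r<\frac{n}{8}$ or $r\leqslant\frac{n}{2}-\log d$.
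\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{section:intro}

Given a deformation family of smooth Fano varieties, one first asks whether its general member is K-polystable, and then whether all its members are.
For threefolds, the first question is answered in \cite{Book}, and the second one is being answered family by family.
For instance, Cheltsov, Fujita, Kishimoto and Okada \cite{CFKO} settled it for divisors of degree $(1,1,2)$ in $\mathbb{P}^1\times\mathbb{P}^1\times\mathbb{P}^2$
by applying the method of Abban and Zhuang \cite{AZ} to explicit flags.

In higher dimensions, the basic families are the complete intersections in projective spaces.
A folklore conjecture predicts that all smooth Fano complete intersections other than linear spaces and quadrics are K-stable.
Campo, DeVleming and Duarte Guerreiro \cite{CDD} proved this for general members.
For smooth hypersurfaces of dimension $n$ and index $r$, the conjecture holds if $r\leqslant 2$ or $n\geqslant r^3$ by \cite{FujitaAlpha,AZ,AZSeshadri}.
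The recent preprint \cite{LiuXu} treats the range $n\geqslant 2r-4$, as well as cubics and quartics, and it gives references to other proofs for cubics.
In codimension $k\geqslant 2$, the published results and preprints known to us cover the following families:
\begin{itemize}
\item intersections of two quadrics \cite{AGP};
\item threefolds of type $(2,3)$ and $(2,2,2)$ \cite{Zhuang,AZSeshadri};
\item complete intersections of index $1$ with $n\geqslant 10k$, or with $k=2$ and $n\geqslant 12$ \cite{Zhuang};
\item hypersurfaces of index $1$ in quadrics \cite{Hu}.
\end{itemize}
Except for intersections of two quadrics, all these varieties have index $1$.

Here we prove the conjecture for indices that grow linearly with the dimension, with no generality assumption and in every codimension.

\begin{maintheorem*}
Let $X$ be a smooth Fano complete intersection of dimension $n\geqslant 2$, degree $d$ and index $r$, and let $c=\lceil\frac{n}{2}\rceil$. Suppose that
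$$
r\sqrt[c]{d}<c.
$$
Then $X$ is K-stable. In particular, this is so if $r<\frac{n}{8}$ or $r\leqslant\frac{n}{2}-\log d$.
\end{maintheorem*}

By \cite{CDS,Tian}, these varieties admit K\"ahler--Einstein metrics.
Families of Fano complete intersections of dimension $n$ and index $r$ correspond to partitions of $n+1-r$.
So, by the Hardy--Ramanujan formula, the proportion of $n$-dimensional families covered by Main Theorem tends to $1$ as $n\to\infty$.
We do not prove the whole conjecture: our argument gives no K-stability for $r\geqslant\frac{n}{2}$,
and for hypersurfaces our range is smaller than the one in \cite{LiuXu}.

The proof uses no classification of special points or subvarieties. It has two new ingredients.
The first is a Lefschetz-type inequality (Theorem~\ref{theorem:Lefschetz}):
at a subvariety of dimension greater than $\frac{n}{2}$, the local stability threshold of the hyperplane class is at least $n+1$, as it is on $\mathbb{P}^n$.
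It takes the place of the multiplicity bounds of Pukhlikov and Suzuki \cite{Pukhlikov,Suzuki}, which become weaker as the codimension grows.
The second (Proposition~\ref{proposition:base-locus}) transfers this inequality to valuations with arbitrary centers:
a destabilizing valuation must be large on a linear system whose base locus has dimension at most $\frac{n}{2}$.
We then finish with the inequality of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}.
The plan of first excluding large centers and then arguing on a linear section comes from birational rigidity; see \cite{Pukhlikov,Zhuang}.

\section{Cycle classes on smooth complete intersections}
\label{section:ci}

Let $X\subset\mathbb{P}^{n+k}$ be a smooth complete intersection of hypersurfaces of degrees $d_1,\ldots,d_k\geqslant 2$, where $n\geqslant 2$,
and let $H$ be its hyperplane class. Set
$$
d=\prod_{i=1}^kd_i,\qquad e=\sum_{i=1}^k(d_i-1),\qquad r=n+1-e.
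$$
Then $-K_X\sim rH$. We do not assume that $r>0$ until the end of Section~\ref{section:proof}.

The homogeneous coordinate ring $R=\bigoplus_mR_m$ of $X$ is Cohen--Macaulay, we have $R_m=H^0(X,mH)$,
and $H^p(X,mH)=0$ for $0<p<n$ and all $m\in\ZZ$.
Put $N_m=\dim R_m$ and $M_m=\sum_{i\geqslant 1}N_{m-i}$. Then
\begin{equation}
\label{equation:mean}
\lim_{m\to\infty}\frac{M_m}{mN_m}=\frac{1}{n+1}.
\end{equation}

Let $u\colon\OO_Y\to\mathcal{K}$ be a morphism in the derived category of a smooth variety $Y$.
We say that $u$ \emph{kills} an ideal sheaf $\mathcal{I}$ if the composition $\mathcal{I}\to\OO_Y\to\mathcal{K}$ is zero in the derived category.
In this case, $u$ kills every ideal sheaf contained in $\mathcal{I}$.

\begin{lemma}
\label{lemma:complex}
Let $a$ be an integer with $0<2a<n$. Then there is a complex of vector bundles
$$
\EE_\bullet=\big[\EE_{2a}\to\cdots\to\EE_1\to\EE_0=\OO_X\big],
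$$
with $\EE_p$ placed in degree $-p$, that has the following properties:
\begin{itemize}
\item[(1)] each $\EE_p$ is a direct sum of line bundles $\OO_X(-lH)$ with $l\geqslant p$;
\item[(2)] the inclusion $u\colon\OO_X=\EE_0\to\EE_\bullet$ kills the ideal sheaf of every irreducible subvariety $Z\subset X$ of codimension $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{C}=\bigoplus_i\OO_X(-d_iH)$ and $\mathcal{V}=\OO_X(-H)^{\oplus(n+k+1)}$.
The conormal and Euler sequences give a locally split complex $[\mathcal{C}\to\mathcal{V}\to\OO_X]$ in degrees $-1,0,1$ whose only cohomology is $\Omega_X^1$ in degree $0$.
Its $a$-th graded exterior power is quasi-isomorphic to $\Omega^a_X$.
Let $\EE_\bullet$ be this exterior power shifted by $a$. Then $\EE_\bullet\simeq\Omega_X^a[a]$ and
$$
\EE_p=\bigoplus_{\substack{2i+b=p\\ i+b\leqslant a}}\mathrm{Sym}^i\mathcal{C}\otimes\Lambda^b\mathcal{V}.
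$$
Since $d_1,\ldots,d_k\geqslant 2$, this gives (1).

We have $H^p(X,\EE_p)=0$ for $0<p\leqslant 2a$, because $2a<n$.
Therefore, the space $\mathrm{Hom}(\OO_X,\EE_\bullet)=H^a(X,\Omega^a_X)$ is spanned by $u$.
Integration over a resolution of $Z$ is a linear function on $H^{n-a}(X,\Omega_X^{n-a})$.
It factors through $H^{n-a}(X,\Omega_X^{n-a}\otimes\OO_Z)$, and it does not vanish on $c_1(H)^{n-a}$.
By Serre duality, it defines a nonzero morphism $\OO_X\to\Omega^a_X[a]$ that factors through $\OO_Z$.
This morphism is a nonzero multiple of $u$, which gives (2).
\end{proof}

We write $\JJ(\mathfrak{c}^\gamma)$ for the multiplier ideal of an ideal sheaf $\mathfrak{c}$ with exponent $\gamma>0$.
The next lemma requires no generality of the divisor $Y'$.

\begin{lemma}
\label{lemma:restriction}
Let $Y'$ be a smooth prime divisor in a smooth variety $Y$, and let $\mathfrak{c}\subset\OO_Y$ be an ideal sheaf such that $\mathfrak{b}=\mathfrak{c}\cdot\OO_{Y'}$ is not zero.
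Let $u\colon\OO_Y\to\mathcal{K}$ be a morphism to a bounded complex of vector bundles.
If $u$ kills $\JJ(\mathfrak{c}^\gamma)$, then $u\vert_{Y'}$ kills $\JJ(\mathfrak{b}^\gamma)$.
\end{lemma}

\begin{proof}
Set $\JJ=\JJ(\mathfrak{c}^\gamma)$. This sheaf is torsion free, so its derived restriction to $Y'$ is $\JJ/\JJ(-Y')$.
Hence, the composition $\JJ/\JJ(-Y')\to\OO_{Y'}\to\mathcal{K}\vert_{Y'}$ is zero.
The adjoint ideal $\mathcal{A}\subset\JJ$ of $\mathfrak{c}^\gamma$ along $Y'$ fits into an exact sequence
$$
0\longrightarrow\JJ(-Y')\longrightarrow\mathcal{A}\longrightarrow\JJ(\mathfrak{b}^\gamma)\longrightarrow 0,
$$
where the surjection is the restriction of functions; see \cite[Theorem~9.5.1]{Lazarsfeld} and its proof.
So, the inclusion $\JJ(\mathfrak{b}^\gamma)\subset\OO_{Y'}$ factors through $\JJ/\JJ(-Y')$, and the assertion follows.
\end{proof}

\section{A Lefschetz-type inequality via Abban--Zhuang refinements}
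\label{section:Lefschetz}

We keep the setting of Section~\ref{section:ci}.
For a prime divisor $F$ over $X$, let $A(F)$ be its log discrepancy, and let
$$
S(F)=\frac{1}{d}\int_0^\infty\mathrm{vol}\big(H-xF\big)dx.
$$
Following \cite{FujitaOdaka}, an \emph{$m$-basis type divisor} is a divisor $D=\frac{1}{mN_m}\sum_i\{g_i=0\}$, where $g_1,\ldots,g_{N_m}$ is a basis of $R_m$.
The maximum $S_m(F)$ of the numbers $\ord_F(D)$ is attained when the basis is compatible with the filtration of $R_m$ given by $\ord_F$.
Any two filtrations admit a common compatible basis \cite[Lemma~3.1]{AZ}.
By \cite[Corollary~3.6]{BlumJonsson}, we have $S_m(F)\to S(F)$, and for every $\epsilon>0$ and all $m\gg 0$ we have
\begin{equation}
\label{equation:BJ}
S_m(E)\leqslant(1+\epsilon)S(E)\quad\text{for all prime divisors $E$ over $X$.}
\end{equation}

\begin{theorem}
\label{theorem:Lefschetz}
Let $F$ be a prime divisor over $X$ whose center has dimension greater than $\frac{n}{2}$. Then
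$$
A(F)\geqslant(n+1)S(F).
$$
\end{theorem}

We will refine $R_m$ along a flag of linear sections as in \cite{AZ}.
Each refinement lowers the degree, and this allows us to remove one more term of the complex $\EE_\bullet$ by Nadel vanishing.

\begin{proof}
Let $Z$ be the center of $F$, and let $a$ be its codimension, so that $0<2a<n$.
Suppose that $\lambda S(F)>A(F)$ for some rational $\lambda<n+1$.
Fix $m\gg 0$ with $\lambda S_m(F)>A(F)$, and set $\gamma=\frac{\lambda}{mN_m}$.

We will choose linear forms $\ell_n,\ldots,\ell_1$ one after another.
Set $R^{(q)}=R/(\ell_{q+1},\ldots,\ell_n)$ and $Y_q=\mathrm{Proj}\,R^{(q)}$.
At stage $q$, we will have a finite list $\mathcal{L}_q$ of spaces of the form $R^{(q)}_b$, each equipped with a complete flag.
Let $\mathfrak{b}_q\subset\OO_{Y_q}$ be the product of the base ideals of all nonzero members of all these flags.
The list $\mathcal{L}_n$ consists of the single space $R_m$ with a complete flag that refines the filtration given by $\ord_F$.
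Then $\gamma\,\ord_F(\mathfrak{b}_n)=\lambda S_m(F)>A(F)$, so that
\begin{equation}
\label{equation:start}
\JJ(\mathfrak{b}_n^\gamma)\subset\mathcal{I}_Z.
\end{equation}

Suppose that $q\geqslant 1$ and $\mathcal{L}_q$ has been constructed. Now choose $\ell_q$ general.
For each space $R^{(q)}_b$ in the list, take a basis compatible with its flag and with the filtration by the subspaces $\ell_q^iR^{(q)}_{b-i}$.
For an element $g$ of this basis, let $U(g)$ be the smallest member of the flag that contains $g$,
let $i(g)$ be the largest $i$ such that $\ell_q^i$ divides $g$, and let
$$
U'(g)=\Big\{h\in R^{(q)}_{b-i(g)}\ \big\vert\ \ell_q^{i(g)}h\in U(g)\Big\}.
$$
For each $i\in\{0,\ldots,b\}$, the images of the spaces $U'(g)$ with $i(g)=i$ form a complete flag in $R^{(q-1)}_{b-i}$.
These flagged spaces make up the list $\mathcal{L}_{q-1}$.
Let $\mathfrak{c}_q\subset\OO_{Y_q}$ be the product of the base ideals of all the spaces $U'(g)$. This nonzero ideal has three properties.

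First, we have $\mathfrak{c}_q\cdot\OO_{Y_{q-1}}=\mathfrak{b}_{q-1}$ by construction, and this ideal is nonzero for $q\geqslant 2$.

Second, the product of $\mathfrak{c}_q$ and a power of $\ell_q$ is contained in $\mathfrak{b}_q$.
Since $\ell_q$ is general, it has order zero along the exceptional divisors of a fixed log resolution of $\mathfrak{b}_q$
and along the divisors on which $\mathfrak{b}_q$ vanishes. This gives
\begin{equation}
\label{equation:smaller}
\JJ(\mathfrak{c}_q^\gamma)\subset\JJ(\mathfrak{b}_q^\gamma).
\end{equation}

Third, the sheaf $\mathfrak{c}_q\otimes\OO_{Y_q}(b_qH)$ is globally generated, where $b_q$ is the sum of the numbers $b\dim R_b^{(q-1)}$ over the list $\mathcal{L}_{q-1}$.
This list contains one space $R^{(q-1)}_{m-i_q-\cdots-i_n}$ for each tuple $(i_q,\ldots,i_n)$ of non-negative integers with sum at most $m$.
The sequence $\ell_q,\ldots,\ell_n$ is regular.
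So, for each $p$ and $i$, the spaces with $i_p\geqslant i$ have total dimension $N_{m-i}$.
Thus $b_q=mN_m-(n-q+1)M_m$, and \eqref{equation:mean} gives $\gamma b_q\to\frac{\lambda q}{n+1}$.
Hence, we may assume that $\gamma b_q<q$ for all $q\in\{1,\ldots,n\}$.
Serre duality and Nadel vanishing now give
\begin{equation}
\label{equation:Nadel}
\mathrm{Ext}^{q-1}_{Y_q}\big(\JJ(\mathfrak{c}_q^\gamma),\OO_{Y_q}(-lH)\big)\cong
H^1\big(Y_q,\OO_{Y_q}(K_{Y_q}+lH)\otimes\JJ(\mathfrak{c}_q^\gamma)\big)^\vee=0\quad\text{for $l\geqslant q$.}
\end{equation}

Let $\EE_\bullet$ be the complex in Lemma~\ref{lemma:complex}, where we put $\EE_p=0$ for $p>2a$.
Let $\EE_{\leqslant q}$ be its subcomplex $[\EE_q\to\cdots\to\EE_0]$. We claim that
\begin{equation}
\label{equation:claim}\tag{$\bigstar_q$}
\text{the morphism $\OO_{Y_q}\to\EE_{\leqslant q}\big\vert_{Y_q}$ kills $\JJ(\mathfrak{b}_q^\gamma)$}
\end{equation}
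for $q=n,\ldots,1$. For $q=n$, this follows from \eqref{equation:start} and Lemma~\ref{lemma:complex}.

Suppose that \eqref{equation:claim} holds, and set $\JJ=\JJ(\mathfrak{c}_q^\gamma)$. We have an exact sequence
$$
\mathrm{Ext}^{q-1}\big(\JJ,\EE_q\vert_{Y_q}\big)\longrightarrow
\mathrm{Hom}\big(\JJ,\EE_{\leqslant q-1}\vert_{Y_q}\big)\longrightarrow
\mathrm{Hom}\big(\JJ,\EE_{\leqslant q}\vert_{Y_q}\big).
$$
Its first term vanishes by \eqref{equation:Nadel} and Lemma~\ref{lemma:complex}.
So, using \eqref{equation:smaller}, we see that $\OO_{Y_q}\to\EE_{\leqslant q-1}\vert_{Y_q}$ kills $\JJ$.
If $q\geqslant 2$, Lemma~\ref{lemma:restriction} gives $(\bigstar_{q-1})$, which proves the claim.
If $q=1$, then $\EE_{\leqslant 0}=\OO_X$, and we have shown that the inclusion $\JJ\subset\OO_{Y_1}$ is the zero map. This is absurd.
\end{proof}

\begin{remark}
\label{remark:sharp}
Both bounds in Theorem~\ref{theorem:Lefschetz} are sharp.
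A smooth hyperplane section has $A=1$ and $S=\frac{1}{n+1}$.
If $X$ is a quadric of even dimension and $F$ is the exceptional divisor of the blow up of a linear subspace of dimension $\frac{n}{2}$,
then $A(F)=\frac{n}{2}$ and $S(F)=\frac{1}{2}$.
\end{remark}

\section{Base loci and subadjunction}
\label{section:base-loci}

Now let $F$ be any prime divisor over $X$. For $\sigma\geqslant 0$, let $B(\sigma)\subset X$ be the set of common zeros of all $g\in R_m$
with $m\geqslant 1$ and $\ord_F(g)\geqslant m\sigma$.
These sets increase with $\sigma$. We have $B(0)=\varnothing$, and $B(\sigma)=X$ for $\sigma\gg 0$.
Each $B(\sigma)$ is cut out by such sections of one suitable degree.

\begin{proposition}
\label{proposition:base-locus}
Let $0\leqslant\sigma'<\sigma$, and let $Z$ be an irreducible component of $B(\sigma)$ such that $\dim Z>\frac{n}{2}$ and $Z\not\subset B(\sigma')$. Then
$$
(n+1)S(F)-A(F)\leqslant e\sigma+(\sigma-\sigma').
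$$
\end{proposition}

To prove this, we construct a section that is large along $F$ and does not vanish on $Z$.
We make $Z$ a log canonical center, find an adjoint section on it by Lemma~\ref{lemma:nonvanishing} from the appendix, and lift this section to $X$.

Here is the notation for this construction. Let $j=\dim Z$, let $x_0,\ldots,x_j$ be general linear forms, and let $y_i=\frac{x_i}{x_0}$.
For a general point $z\in Z$, the functions $y_i-y_i(z)$ with $1\leqslant i\leqslant j$ are local coordinates on $Z$ at $z$.
For a primitive vector $\mu\in\ZZ_{>0}^j$, let $v_{z,\mu}$ be the monomial valuation with weights $\mu$ in these coordinates.
Its log discrepancy is $|\mu|=\mu_1+\cdots+\mu_j$.

Let $\pi\colon\widetilde{X}\to X$ be a projective birational morphism with $\widetilde{X}$ smooth,
and let $E\subset\widetilde{X}$ be a smooth prime divisor such that $\pi(E)=Z$ and the general fiber of $E\to Z$ is irreducible.
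Then the functions $y_i-y_i(z)$ form a regular system of parameters on $E$ at the generic point of the fiber over $z$.
Let $\widetilde{v}_{z,\mu}$ be the monomial valuation on $E$ with weights $\mu$ in these parameters. It extends $v_{z,\mu}$.
For an effective $\QQ$-divisor $D$ on $X$, we put $D_E=(\pi^*D-\ord_E(D)E)\vert_E$.
If $Z=X$, we let instead $E=X$, $\ord_E=0$, $D_E=D$ and $\widetilde{v}_{z,\mu}=v_{z,\mu}$.

\begin{lemma}
\label{lemma:shift}
There is an $m$-basis type divisor $D$ compatible with $\ord_F$ and $\ord_E$ such that
$$
\widetilde{v}_{z,\mu}(D_E)\geqslant\frac{M_m}{mN_m}|\mu|.
$$
\end{lemma}

\begin{proof}
Order $\ZZ^j$ first by the $\mu$-weight and then lexicographically.
For a nonzero form $g\in R$, let $\beta(g)\in\ZZ_{\geqslant 0}^j$ be the smallest exponent that occurs
in the expansion of a local equation of $\{g=0\}_E$ in the parameters $y_i-y_i(z)$.
Then $g\mapsto(\ord_E(g),\beta(g))$ is a valuation with values in the lexicographic product $\ZZ\times\ZZ^j$.
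Choose a basis of $R_m$ compatible with this valuation and with $\ord_F$.

The form $x_i-y_i(z)x_0$ has $\ord_E=0$, and its exponent $\beta$ is the $i$-th unit vector.
Multiplication by its $l$-th power embeds the associated graded space of $R_{m-l}$ into the part of the associated graded space of $R_m$ where $\beta_i\geqslant l$.
So, at least $N_{m-l}$ elements of the basis have $\beta_i\geqslant l$.
Summing over $l\geqslant 1$, we see that the sum of $\beta_i$ over the basis is at least $M_m$.
It remains to note that $\widetilde{v}_{z,\mu}(\{g=0\}_E)=\mu\cdot\beta(g)$.
\end{proof}

\begin{lemma}
\label{lemma:Z-is-X}
Proposition~\ref{proposition:base-locus} holds if $Z=X$.
\end{lemma}

\begin{proof}
Let $\pi\colon\widetilde{X}\to X$ be a smooth projective model that contains $F$.
Take a rational $\epsilon\in(0,1)$, and set $\lambda=(1-\epsilon)(n+1)$, $b=\lfloor\lambda S_m(F)\rfloor$ and $\Lambda=(n+1)\pi^*H-bF$.
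If $D$ is the divisor in Lemma~\ref{lemma:shift}, then
$$
\pi^*\Big(\lambda D+\frac{\epsilon(n+1)}{n}\sum_{i=1}^n\big\{x_i=y_i(z)x_0\big\}\Big)-bF\sim_{\QQ}\Lambda
$$
is effective and big. By \eqref{equation:mean}, its value at $v_{z,\mu}$ is at least $(1+\frac{\epsilon}{2n})|\mu|$
once $m$ is large, independently of $z$ and $\mu$.
So, Lemma~\ref{lemma:nonvanishing} gives a nonzero section of $K_{\widetilde{X}}+\Lambda\sim e\pi^*H+K_{\widetilde{X}/X}-bF$.
This is a nonzero $g\in R_e$ with
$$
\ord_F(g)\geqslant b+1-A(F)>\lambda S_m(F)-A(F).
$$
But $\ord_F(g)\leqslant e\sigma$, since $B(\sigma)=X$. Now let $m\to\infty$ and $\epsilon\to 0$.
\end{proof}

For $Z\ne X$, we use Kawamata's subadjunction \cite{Kawamata} in the following form;
see \cite[Theorem~0.2]{Ambro} and \cite[\S~8.6]{Kollar}.
Let $\Delta$ be an effective $\QQ$-divisor on $X$.
Suppose that $(X,\Delta)$ is log canonical at the generic point of $Z$, that it has a unique log canonical place $E$ there, and that the center of $E$ is $Z$.
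Then the general fiber of $E\to Z$ is irreducible.
Let $f\colon E'\to Z'$ be a morphism of smooth projective varieties that birationally dominates $E\to Z$,
and let $K_{E'}+\Delta'$ be the pullback of $K_X+\Delta$ given by adjunction.
The \emph{discriminant} of $\Delta'$ is the divisor $\sum_P(1-c_P)P$, where $P$ runs through the prime divisors in $Z'$,
and $c_P$ is the largest real number such that $(E',\Delta'+c_Pf^*P)$ is sub log canonical over the generic point of $P$.
The theorem says that, on every sufficiently high model $Z'$,
the pullback of $K_X+\Delta$ is $\QQ$-linearly equivalent to the sum of $K_{Z'}$, the discriminant and a nef $\QQ$-divisor.

\begin{proof}[Proof of Proposition~\ref{proposition:base-locus}]
By Lemma~\ref{lemma:Z-is-X}, we may assume that $Z\ne X$. Let $\xi$ be the generic point of $Z$.
Take a small rational $\epsilon>0$, and set $\lambda=(1-\epsilon)(n+1)$. Fix $m\gg 0$ such that \eqref{equation:BJ} holds, and
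$$
S_m(F)\geqslant(1-\epsilon)S(F),\qquad \frac{M_m}{mN_m}\geqslant\frac{1-\epsilon}{n+1}.
$$
By Theorem~\ref{theorem:Lefschetz} and \eqref{equation:BJ}, the pair $(X,\lambda D)$ is klt at $\xi$ for every $m$-basis type divisor $D$.

\smallskip
\emph{Step 1. We make $Z$ a log canonical center.}
Choose $m_0$ such that the linear system of all $g\in R_{m_0}$ with $\ord_F(g)\geqslant m_0\sigma$ has base locus $B(\sigma)$,
and let $\mathfrak{a}$ be its base ideal. Set
$$
t=\min_D\mathrm{lct}_\xi\big(X,\lambda D;\mathfrak{a}^{1/m_0}\big),
$$
where $D$ runs through all $m$-basis type divisors.
They form a bounded family, so the threshold takes finitely many values.
Thus $t$ is a positive rational number, and the minimum is attained at some $D_0$.

Fix an integer $w>t$. For every $D$, let $\Gamma_D\sim_{\QQ}H$ be the sum of $w$ general members of our linear system, divided by $wm_0$.
Then $(X,\lambda D+t\Gamma_D)$ is log canonical at $\xi$.
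For $D=D_0$, the only log canonical center that contains $\xi$ is $Z$, because $Z$ is a component of $B(\sigma)$.
By tie breaking \cite[\S~8.7]{Kollar}, there is an effective $\QQ$-divisor $\Theta\sim_{\QQ}\theta H$ such that $(X,\Theta)$ is log canonical at $\xi$
and has a unique log canonical place $E$ there, which is also a log canonical place of $(X,\lambda D_0+t\Gamma_{D_0})$.
In particular, the center of $E$ is $Z$, and
$$
A(E)=\lambda\,\ord_E(D_0)+\frac{t}{m_0}\ord_E(\mathfrak{a}).
$$

Let us call $G=\lambda D+t\Gamma_D$ \emph{special} if $D$ is compatible with both $\ord_E$ and $\ord_F$.
In this case $\ord_E(D)\geqslant\ord_E(D_0)$, and $(X,G)$ is log canonical at $\xi$. So, we have
\begin{equation}
\label{equation:special}
\ord_E(G)=A(E),\qquad \ord_F(G)\geqslant\lambda S_m(F)+t\sigma.
\end{equation}
Choose $m_1$ such that $m_1G\in|m_1(\lambda+t)H|$ for all special $G$, and let $\mathcal{W}$ be the linear system spanned by these divisors.

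Since $Z\not\subset B(\sigma')$, there is an effective $\QQ$-divisor $\Gamma'\sim_{\QQ}H$ such that $Z\not\subset\mathrm{Supp}(\Gamma')$ and $\ord_F(\Gamma')\geqslant\sigma'$.
Take a rational $\eta\in(0,\epsilon]$ with $\eta\theta\leqslant\epsilon$, set $\kappa=8n\epsilon$, and take $s\in[0,1)$ such that
$$
b=(1-\eta)(\lambda+t)+\eta\theta+s+\kappa-r
$$
is an integer. For special $G$, put $\Delta_G=(1-\eta)G+\eta\Theta+s\Gamma'$.
Then $K_X+\Delta_G\sim_{\QQ}(b-\kappa)H$, the pair $(X,\Delta_G)$ is log canonical at $\xi$, and $E$ is its only log canonical place there.

Let $\pi\colon\widetilde{X}\to X$ be a log resolution of $\mathcal{W}$ and $\Theta+\Gamma'$ that contains $E$ and $F$,
and let $W$ be the fixed part of $\pi^*\mathcal{W}$ divided by $m_1$. Define a $\QQ$-divisor $\Phi$ by
$$
K_{\widetilde{X}}+E+\Phi=\pi^*\big(K_X+\eta\Theta+s\Gamma'\big)+(1-\eta)W.
$$
By \eqref{equation:special}, the divisor $E$ is not a component of $\Phi$. For special $G$, we have
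\begin{equation}
\label{equation:pullback}
\pi^*\big(K_X+\Delta_G\big)=K_{\widetilde{X}}+E+\Phi+(1-\eta)\big(\pi^*G-W\big),
\end{equation}
where $\pi^*G-W$ is effective and nef, and its support does not contain $E$.

\smallskip
\emph{Step 2. We find a section on a model of $Z$.}
Take a resolution of $Z$. Only finitely many prime divisors in $E$ are mapped to its subvarieties of codimension at least $2$,
and each of them induces a divisorial valuation of $\mathbb{C}(Z)$.
Extracting these valuations, we get a smooth projective model $Z'\to Z$ on which the image of every prime divisor in $E$ has codimension at most $1$.
Choose a smooth model $E'\to E$ with a morphism $f\colon E'\to Z'$. We denote the pullbacks of $H$ to the models of $Z$ also by $H$.

Let $K_{E'}+\Phi'$ be the pullback of $K_E+\Phi\vert_E$, and let $K_{E'}+\Delta'_G$ be the pullback of $K_X+\Delta_G$.
Then $\Delta'_G\geqslant\Phi'$ by \eqref{equation:pullback}. In particular, the pair $(E',\Phi')$ is sub klt over the generic point of $Z'$.
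Let $\Psi$ be the discriminant of $\Phi'$ on $Z'$, defined by the same formula as above, and set
$$
\Lambda=bH-K_{Z'}-\lfloor\Psi\rfloor.
$$
Note that $\Psi$ and $\Lambda$ do not depend on $G$. Let us check that $\Lambda$ satisfies the conditions of Lemma~\ref{lemma:nonvanishing}.

Take a general point $z\in Z'$ and a primitive vector $\mu\in\ZZ^j_{>0}$.
Let $D$ be the divisor given by Lemma~\ref{lemma:shift}, and let $G=\lambda D+t\Gamma_D$.
Near the generic point of $f^{-1}(z)$, the map $E'\to E$ is an isomorphism, and no component of $\Phi$ or $W$ other than $E$ passes through this point.
So, \eqref{equation:pullback} gives
$$
\widetilde{v}_{z,\mu}\big(\Delta'_G\big)\geqslant(1-\eta)\lambda\,\widetilde{v}_{z,\mu}(D_E)\geqslant(1-\epsilon)^3|\mu|\geqslant(1-3\epsilon)|\mu|.
$$

Let $\rho\colon Z''\to Z'$ be a sufficiently high smooth model that contains the divisor $P$ with $\ord_P=v_{z,\mu}$,
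and let $\Psi_G$ be the discriminant of $\Delta_G'$ on $Z''$.
The valuation $\widetilde{v}_{z,\mu}$ extends $\ord_P$, and its log discrepancy with respect to $(E',\Delta_G')$ is at most $3\epsilon|\mu|$.
Thus, we have
$$
\ord_P(\Psi_G)\geqslant 1-3\epsilon|\mu|.
$$
By subadjunction, the divisor $(b-\kappa)H-K_{Z''}-\Psi_G$ is nef.
Adding $\frac{\kappa}{2}H$, we get a big divisor, which is $\QQ$-linearly equivalent to an effective $\QQ$-divisor $T$. Set
$$
\Xi=K_{Z''/Z'}+\Psi_G+T\sim_{\QQ}\rho^*\Big(\big(b-\tfrac{\kappa}{2}\big)H-K_{Z'}\Big).
$$
Then $\Xi=\rho^*\rho_*\Xi$, so that
$$
v_{z,\mu}(\rho_*\Xi)=\ord_P(\Xi)\geqslant\big(|\mu|-1\big)+\big(1-3\epsilon|\mu|\big)=(1-3\epsilon)|\mu|.
$$
Moreover, we have $\rho_*\Xi\geqslant\rho_*\Psi_G\geqslant\Psi$, because $\Delta_G'\geqslant\Phi'$. Therefore, the divisor
$$
\rho_*\Xi-\lfloor\Psi\rfloor+\frac{\kappa}{2j}\sum_{i=1}^j\big\{x_i=y_i(z)x_0\big\}\sim_{\QQ}\Lambda
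$$
is effective and big. Since $z\notin\mathrm{Supp}(\Psi)$ and $\frac{\kappa}{2j}\geqslant 4\epsilon$, its value at $v_{z,\mu}$ is at least $(1+\epsilon)|\mu|$.
Hence $|K_{Z'}+\Lambda|\ne\varnothing$ by Lemma~\ref{lemma:nonvanishing}.
In other words, there is a divisor $C\sim bH$ on $Z'$ with $C\geqslant\lfloor\Psi\rfloor$.

\smallskip
\emph{Step 3. We lift the section to $X$.}
Let $Q$ be a prime divisor in $E$, and let $\phi$ be its coefficient in $\Phi\vert_E$. We claim that $\ord_Q(f^*C)\geqslant\lfloor\phi\rfloor$.
If $Q$ dominates $Z'$, this holds because $\phi<1$.
Otherwise, the image of $Q$ is a prime divisor $P'\subset Z'$. Set $l=\ord_Q(f^*P')$, and let $1-c_{P'}$ be the coefficient of $P'$ in $\Psi$.
Then $\phi+lc_{P'}\leqslant 1$, so that
$$
\ord_Q(f^*C)\geqslant l\lfloor 1-c_{P'}\rfloor>-lc_{P'}\geqslant\phi-1.
$$
This proves the claim. As $E+\Phi$ has simple normal crossing support, we conclude that $(b\pi^*H-\lfloor\Phi\rfloor)\vert_E$ has a nonzero section.

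By \eqref{equation:pullback}, we have
$$
b\pi^*H-\lfloor\Phi\rfloor-E\sim_{\QQ}K_{\widetilde{X}}+\{\Phi\}+(1-\eta)\big(\pi^*G-W\big)+\kappa\pi^*H.
$$
So, by the Kawamata--Viehweg vanishing theorem, our section extends to a section of $b\pi^*H-\lfloor\Phi\rfloor$.
All components of $\Phi$ with negative coefficients are $\pi$-exceptional.
Thus, we obtain $g\in R_b$ that does not vanish on $Z$ and satisfies $\pi^*\{g=0\}\geqslant\lfloor\Phi\rfloor$.
The definition of $\Phi$ and \eqref{equation:special} now give
$$
\ord_F(g)\geqslant(1-\eta)\big(\lambda S_m(F)+t\sigma\big)+s\sigma'-A(F).
$$
This also holds if $F=E$, since then the right hand side is not positive.

On the other hand, we have $\ord_F(g)\leqslant b\sigma$, because $g$ does not vanish on $Z\subset B(\sigma)$.
When we compare these two bounds, the terms containing $t$ cancel, and we get
$$
(1-\eta)\lambda S_m(F)-A(F)\leqslant\big((1-\eta)\lambda-r+\eta\theta+\kappa\big)\sigma+s(\sigma-\sigma').
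$$
Hence $(1-\epsilon)^3(n+1)S(F)-A(F)\leqslant\big(e+(8n+1)\epsilon\big)\sigma+(\sigma-\sigma')$. It remains to let $\epsilon\to 0$.
\end{proof}

\section{Proof of Main Theorem}
\label{section:proof}

Let $F$ be a prime divisor over $X$, and let $c=\lceil\frac{n}{2}\rceil$. In the notation of Section~\ref{section:base-loci}, set
$$
\tau=\sup\Big\{\sigma\geqslant 0\ \big\vert\ \dim B(\sigma)\leqslant\tfrac{n}{2}\Big\}.
$$
We bound this number from both sides.

\begin{lemma}
\label{lemma:tau-lower}
One has $(n+1)S(F)-A(F)\leqslant e\tau$.
\end{lemma}

\begin{proof}
Take $\sigma>\tau$, and set $\sigma'=\max\{0,2\tau-\sigma\}$.
Then $B(\sigma)$ has a component $Z$ of dimension greater than $\frac{n}{2}$, while $\dim B(\sigma')\leqslant\frac{n}{2}$.
Apply Proposition~\ref{proposition:base-locus}, and let $\sigma\to\tau$.
\end{proof}

\begin{lemma}
\label{lemma:tau-upper}
One has $c\tau\leqslant\sqrt[c]{d}\,A(F)$.
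\end{lemma}

\begin{proof}
We may assume that $\tau>0$. Take $\sigma\in(0,\tau)$.
Choose $m$ such that the sections $g\in R_m$ with $\ord_F(g)\geqslant m\sigma$ cut out $B(\sigma)$, and let $\mathfrak{a}$ be their base ideal.
Let $P$ be a closed point in the center of $F$, and let $Y$ be a general $c$-dimensional linear section of $X$ through $P$.
Then $Y$ is smooth at $P$. The set $Y\cap B(\sigma)$ contains $P$, and it is finite because $\dim B(\sigma)\leqslant n-c$.

Let $\mathfrak{a}_Y=\mathfrak{a}\cdot\OO_{Y,P}$. Inversion of adjunction gives
$$
\mathrm{lct}(\mathfrak{a}_Y)\leqslant\mathrm{lct}_P(\mathfrak{a})\leqslant\frac{A(F)}{m\sigma}.
$$
By B\'ezout's theorem, the Hilbert--Samuel multiplicity of $\mathfrak{a}_Y$ is at most $dm^c$.
By \cite{dFEM}, an ideal of finite colength at a smooth point of a $c$-dimensional variety satisfies $\mathrm{mult}\cdot\mathrm{lct}^c\geqslant c^c$.
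Thus $d\,A(F)^c\geqslant(c\sigma)^c$. Now let $\sigma\to\tau$.
\end{proof}

These two lemmas give the following estimate, which holds for every smooth complete intersection, Fano or not.

\begin{theorem}
\label{theorem:delta}
For every prime divisor $F$ over $X$, one has
$$
\frac{A(F)}{S(F)}\geqslant\frac{(n+1)c}{c+e\sqrt[c]{d}}.
$$
\end{theorem}

Suppose now that $X$ is Fano and $r\sqrt[c]{d}<c$. Then $r<n+1$, so that $e>0$, and
$$
r\big(c+e\sqrt[c]{d}\big)<rc+ec=(n+1)c.
$$
Since $-K_X\sim rH$, Theorem~\ref{theorem:delta} gives
$$
\delta(X)=\inf_F\frac{A(F)}{rS(F)}\geqslant\frac{(n+1)c}{r\big(c+e\sqrt[c]{d}\big)}>1.
$$
By \cite{FujitaOdaka,BlumJonsson}, the variety $X$ is uniformly K-stable. In particular, it is K-stable.

Finally, let us check the two special cases.
We have $d_i\leqslant 2^{d_i-1}$ for every $i$, so $d\leqslant 2^e\leqslant 2^n\leqslant 4^c$.
Hence, if $r<\frac{n}{8}$, then $r\sqrt[c]{d}\leqslant 4r<c$.
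If $r\leqslant\frac{n}{2}-\log d$, then $d>1$ and
$$
\frac{c}{\sqrt[c]{d}}=c\exp\Big(-\frac{\log d}{c}\Big)>c-\log d\geqslant r.
$$
Main Theorem is proved.

\appendix

\section{A nonvanishing lemma}
\label{section:nonvanishing}

Let $V$ be a smooth projective variety of dimension $j\geqslant 1$, and let $y_1,\ldots,y_j$ be algebraically independent rational functions on $V$.
For a general point $z\in V$ and a primitive vector $\mu\in\ZZ^j_{>0}$,
let $v_{z,\mu}$ be the monomial valuation with weights $\mu$ in the coordinates $y_i-y_i(z)$.
The proof below combines the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL} with Newton--Okounkov bodies \cite{LazarsfeldMustata}.

\begin{lemma}
\label{lemma:nonvanishing}
Let $\Lambda$ be a big Cartier divisor on $V$, and let $\epsilon>0$.
Suppose that, for every $z$ in a dense open subset of $V$ and every primitive $\mu\in\ZZ^j_{>0}$,
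there is an effective $\QQ$-divisor $G\sim_{\QQ}\Lambda$ such that $v_{z,\mu}(G)\geqslant(1+\epsilon)|\mu|$.
Then $H^0(V,K_V+\Lambda)\ne 0$.
\end{lemma}

\begin{proof}
For a nonzero section $g$ of $m\Lambda$, let $\nu_z(g)\in\ZZ_{\geqslant 0}^j$ be the lexicographically smallest exponent in its Taylor expansion at $z$.
For each $m$, the set $\Sigma_m$ of these exponents is the same for all $z$ in a dense open subset.
Fix a very general point $z$, and set
$$
\Sigma=\bigcup_{m\geqslant 1}\tfrac{1}{m}\Sigma_m\subset\QQ_{\geqslant 0}^j.
$$
This set is closed under rational convex combinations, and it is bounded \cite[\S~1]{LazarsfeldMustata}.

We claim that $\Sigma$ is also closed under decreasing coordinates within $\QQ_{\geqslant 0}^j$.
Let $\alpha\in\Sigma_m$ with $\alpha_i>0$.
Then there are sections $g_{z'}\in H^0(V,m\Lambda)$ with $\nu_{z'}(g_{z'})=\alpha$ that depend holomorphically on a point $z'$ near $z$.
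In a local trivialization, write
$$
g_{z'}=\sum_{\beta\geqslant\alpha}c_\beta(z')\big(y-y(z')\big)^\beta,
$$
where the order is lexicographic.
The derivative of $g_{z'}$ with respect to the parameter $y_i(z')$ is again a section of $m\Lambda$,
and its smallest exponent is obtained from $\alpha$ by lowering $\alpha_i$ by one.
The claim follows after clearing denominators.

Next, the set $\Sigma$ contains a point whose coordinates are all greater than $1$.
Indeed, otherwise its convex hull is disjoint from the open convex set $(1,\infty)^j$.
Then there is a nonzero $\mu\in\mathbb{R}^j_{\geqslant 0}$ with $\mu\cdot\alpha\leqslant|\mu|$ for all $\alpha\in\Sigma$.
Since $\Sigma$ is bounded, we can perturb and rescale $\mu$ to a primitive vector in $\ZZ_{>0}^j$ with $\mu\cdot\alpha<(1+\epsilon)|\mu|$ for all $\alpha\in\Sigma$.
This contradicts our assumption, because $v_{z,\mu}(g)\leqslant\mu\cdot\nu_z(g)$.

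Thus, there are a rational number $t\in(0,1)$ and an effective $\QQ$-divisor $G\sim_{\QQ}(1-t)\Lambda$ such that $\nu_z(G)=(1,\ldots,1)$.
Choose positive weights $\mu$ for which the lexicographically smallest monomial of an equation of a multiple of $G$ is its only monomial of minimal weight.
These weights degenerate $G$ to the sum of the coordinate hyperplanes.
So, the pair $(V,G)$ is log canonical at $z$ by semicontinuity of log canonical thresholds,
and $v_{z,\mu}$ is a log canonical place with center $z$.

Write $\Lambda\sim_{\QQ}L+T$, where $L$ is ample and $T$ is effective. Since $z$ is very general, we may assume that $z\notin\mathrm{Supp}(T)$.
Take a positive rational number $a$ smaller than the Seshadri constant of $\frac{t}{2}L$ at $z$.
For small rational $\eta>0$, the divisor $\eta G+\frac{t}{2}L$ is ample, and $z$ is an isolated zero of the multiplier ideal
$$
\JJ=\JJ\big(V,(1-\eta)G+tT;\mathfrak{m}_z^a\big).
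$$
Since $\Lambda-(1-\eta)G-tT\sim_{\QQ}\eta G+tL$, Nadel vanishing gives $H^1(V,\OO_V(K_V+\Lambda)\otimes\JJ)=0$.
Hence $K_V+\Lambda$ has a section that does not vanish at $z$.
\end{proof}

\end{document}
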